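# Diagonalization of commuting operators modulo the trace class and arbitrary normed ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when a commuting tuple of self-adjoint operators is diagonalizable modulo a given separable symmetrically normed ideal. We also compute Voiculescu's quasicentral modulus of the tuple, up to constants depending only on the number of operators. No regularity of the ideal or of the spectral measure is assumed. In particular, a normal operator is the sum of a diagonal operator and a trace class operator if and only if its spectral measure is carried by a set of zero length.

## 1. Introduction

Let $\tau=(T_1,\dots,T_n)$ be commuting bounded self-adjoint operators on a separable Hilbert space, and let $\mu_\xi$ denote the joint spectral measure of a vector $\xi$. For a symmetric norming function $\Phi$, put $|A|_\Phi=\Phi(s_1(A),s_2(A),\dots)$, where $s_i(A)$ are the singular values. Let $\mathfrak S_\Phi$ be the closure of the finite rank operators in this norm. The dual norm of a nonnegative family $\lambda$ is
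$$\Phi^*(\lambda)=\sup\Big\{\sum\lambda_i\beta_i:\ \beta\ge0\text{ finitely supported},\ \Phi(\beta)\le1\Big\}\in[0,\infty].$$

The *diagonalization problem* asks when there are operators $D_j$, diagonal in a common orthonormal basis, with $T_j-D_j\in\mathfrak S_\Phi$. Voiculescu [V1, §1 and Cor. 2.6] proved that this happens exactly when the *quasicentral modulus*
$$k_\Phi(\tau)=\inf\ \liminf_{m\to\infty}\ \max_j|[T_j,A_m]|_\Phi$$
vanishes. The infimum is over sequences of finite rank operators $0\le A_m\le1$ converging weakly to $1$. The problem is to decide this from the spectral measure.

### Previous results

- For $n=1$ the answer is classical. Every self-adjoint operator is diagonalizable modulo every ideal other than the trace class (Weyl, von Neumann, Kuroda). It is diagonalizable modulo the trace class exactly when it is purely singular (Kato, Rosenblum, Carey–Pincus). See the survey [V2].
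- Voiculescu [V1] computed $k_\Phi$ for the Lorentz $(n,1)$ ideal. Bercovici and Voiculescu [BV] proved the analogue of Kuroda's theorem.
- David and Voiculescu [DV] showed that a measure with $\mu(B(x,r))\le Cr^p$ obstructs diagonalization modulo the Lorentz $(p,1)$ ideal, **provided $p>1$**. This was extended to other Lorentz ideals in [BKK]. The formulas for $k_\Phi$ on special fractals in [V3, II, Gl] rest on [DV].
- Xia obtained criteria for the Schatten classes with $1<p<\infty$ and for other special classes of ideals [X2, X3, X4]. In [X5] he gave a sufficient condition valid for every ideal and left its necessity open.
- Xia [X1] proved that the part of $\tau$ which is not diagonalizable modulo the trace class is invariant, up to unitary equivalence, under trace class perturbations.

To our knowledge, no necessary and sufficient spectral condition was known for general $\Phi$, or for the trace class when $n\ge2$.

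### New results

Realize $\tau$ as multiplication by the coordinates on $L^2(X,\mu)$, where $X=\mathbb R^n\times\mathbb N$ and $\mu$ is finite. Let $\mathcal D_k$ be the set of half-open dyadic cubes $I$ of side $\ell(I)\le2^{-k}$, in $\mathbb R^n$ or in the sheets of $X$ as appropriate. For a finite positive measure $\nu$ put
$$\lambda^k(\nu)=\big(\nu(I)/\ell(I)\big)_{I\in\mathcal D_k},$$
and define
$$\gamma_\Phi(\tau)=\sup_{k\ge0}\ \sup\{\nu(X):\ \nu\ll\mu,\ \Phi^*(\lambda^k(\nu))\le1\}.$$

**Theorem A.** *There is $c_n>0$ such that, for every $\Phi$ and every $\tau$,*
$$c_n\gamma_\Phi(\tau)\le k_\Phi(\tau)\le32\,\gamma_\Phi(\tau).$$
*In particular, $\tau$ is diagonalizable modulo $\mathfrak S_\Phi$ if and only if $\Phi^*(\lambda^0(\mu_\xi))=\infty$ for every $\xi\ne0$.*

Write $k_1$ for the trace class modulus and $\mathcal H^1$ for one-dimensional Hausdorff measure.

**Theorem B.** *With constants depending only on $n$,*
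$$k_1(\tau)\asymp\inf_m\int_{\mathbb R^n}m\,d\mathcal H^1,$$
*where $m$ runs over the Borel versions of the multiplicity function of $\tau$. In particular, $\tau$ is diagonalizable modulo the trace class if and only if its spectral measure is carried by an $\mathcal H^1$-null set.*

Decompose $\tau=\tau_c\oplus\tau_s$, where the spectral measure of $\tau_s$ is carried by an $\mathcal H^1$-null set and that of $\tau_c$ vanishes on all such sets.

**Corollary C.** *If two commuting tuples $\tau,\tau'$ are unitarily equivalent modulo the trace class, then $\tau_c$ and $\tau'_c$ are unitarily equivalent. The converse holds if $\tau,\tau'$ have the same joint spectrum and no isolated joint eigenvalues of finite multiplicity.*

The main new assertions are the lower bounds, and hence the "only if" statements. The qualitative "if" statements belong to the line of work of Voigt [Vo] and Xia [X5], and we claim no novelty for them. We prove both directions.

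For an example, take a planar self-similar set $F$ of dimension one with strong separation, whose maps generate a dense group of rotations. Every orthogonal projection of $F$ has length zero [E]. Let $T$ be multiplication by $z$ on $L^2(\mathcal H^1|_F)$. Then every $\operatorname{Re}(e^{i\theta}T)$ is diagonalizable modulo the trace class, but by Theorem B the operator $T$ is not.

The lower bounds come from one inequality.

**Theorem D.** *There are a real even function $K\in C_c^\infty(\mathbb R^n)$ with $K(0)=1$ and a constant $C_n$ with the following property. Let $\mu$ be a finite compactly supported measure on $\mathbb R^n$ such that $\lambda^k(\mu)$ is bounded, with decreasing rearrangement $(\lambda_i^*)$. Then every finite rank operator $A$ on $L^2(\mu)$, with kernel $A(x,y)$, satisfies*
$$\Big|\iint A(x,y)K(2^k(x-y))\,d\mu(x)\,d\mu(y)\Big|\le C_n\sum_{j=1}^n\sum_i\lambda_i^*\,s_i([T_j,A]).$$

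### Method

The tree picture behind our criterion is that of the parent–child spectral triple of Guido and Isola [GI, §2.4]. It replaces differentiation on a fractal by difference quotients between parents and children in a tree, and recovers the geometry by summing along lines of descent. For the dyadic tree, $\lambda^0(\nu)$ is essentially their $|D|$ weighted by the masses of the cells.

We also use parent–child differences, along a Markov chain of overlapping hat functions adapted to an arbitrary measure. The vector kernel $B(x,y)=(x-y)A(x,y)$ of the commutators is parallel to $x-y$. Parent–child differences of this constraint produce correction terms that can be subtracted from one factor of $B$ without changing $B$ (§3). The corrections damp that factor wherever the measure fails to lie along a line. A Fourier identity handles the remaining, nearly linear, behaviour (§5).

The splitting into cancellative terms and paraproducts follows the pattern of $T(1)$ theorems. Lemma 4.1 is in the spirit of Rochberg–Semmes [RS]. The identity in §5 is related to the conical energy identities of Chang–Tolsa [CT].

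Sections 2–7 prove Theorem D. By dilation we take $k=0$. All implicit constants depend only on $n$.

## 2. The parent–child chain

A vertex $P$ of level $k\ge0$ has a position $x_P\in2^{-k}\mathbb Z^n$, a size $\ell_P=2^{-k}$, and a hat function
$$\psi_P(x)=\prod_j\big(1-|x_j-x_{P,j}|/\ell_P\big)_+.$$
At each level these functions sum to $1$. For $Q$ of level $k+1$ put $p_{PQ}=\psi_P(x_Q)$. Multilinear interpolation gives
$$\psi_P=\sum_Qp_{PQ}\psi_Q,\qquad\sum_Pp_{PQ}=1.$$
Call $Q$ a *child* of $P$ if $p_{PQ}>0$. In that case $p_{PQ}\ge2^{-n}$ and $\operatorname{supp}\psi_Q\subset\operatorname{supp}\psi_P$. More generally, a vertex $Q$ of higher level descends from $P$ exactly when $\psi_P(x_Q)>0$.

Let $\mu_P=\int\psi_P\,d\mu$. We keep only the vertices with $\mu_P>0$, and write $V_k$ for the finite set of those of level $k$. Every parent of a retained vertex is retained. Put
$$\langle f\rangle_P=\mu_P^{-1}\int f\psi_P\,d\mu,\qquad \operatorname{Cov}_P(f,g)=\langle fg\rangle_P-\langle f\rangle_P\langle g\rangle_P.$$

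Consider the Markov chain that passes from $P$ to its child $Q$ with probability $p_{PQ}\mu_Q/\mu_P$. Write $\mathbb E_P$ for expectation when it starts at $P$. Under $\mathbb E_P$, the letter $Q$ denotes the first child. The increment $\Delta f=\langle f\rangle_Q-\langle f\rangle_P$ has mean zero, and
$$\sum_{P\in V_k}\mu_P\,\mathbb E_Pt_{PQ}=\sum_{Q\in V_{k+1}}\mu_Q\sum_Pp_{PQ}t_{PQ}.\tag{2.1}$$

Let $\Delta_jf$, $j\ge0$, be the successive increments along the chain. For Lipschitz $\varphi$, iterating the identity $\operatorname{Cov}_P(\varphi,f)=\mathbb E_P\Delta\varphi\Delta f+\mathbb E_P\operatorname{Cov}_Q(\varphi,f)$ gives
$$\operatorname{Cov}_P(\varphi,f)=\sum_{j\ge0}\mathbb E_P\,\Delta_j\varphi\,\Delta_jf.\tag{2.2}$$
The remainder tends to zero because the supports shrink.

Call a family of seminorms $t_P(f)$, on real or $\mathbb R^n$-valued $L^2(\mu)$, *Bessel* if each $t_P^2$ is a quadratic form of rank $\lesssim1$ and
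$$\sum_P\mu_Pt_P(f)^2\lesssim\|f\|^2.$$
By (2.1), if $t_P$ is Bessel then so is $(\mathbb E_Pt_Q^2)^{1/2}$.

Call a family of functions $\varphi_P$ *regular* if $\sup|\varphi_P|+\ell_P\operatorname{Lip}\varphi_P\lesssim1$ on $\operatorname{supp}\psi_P$.

**Lemma 2.1.** *The family $(\mathbb E_P|\Delta f|^2)^{1/2}$ is Bessel. So is $|\operatorname{Cov}_P(\varphi_P,f)|$, for every regular family $\varphi_P$.*

*Proof.* The rank bounds are clear. By (2.1),
$$\sum_{V_k}\mu_P\mathbb E_P|\Delta f|^2=\sum_{V_{k+1}}\mu_Q|\langle f\rangle_Q|^2-\sum_{V_k}\mu_P|\langle f\rangle_P|^2.$$
The sum over $k$ telescopes and is at most $\|f\|^2$.

Since $|\Delta_j\varphi_P|\lesssim2^{-j}$, (2.2) gives
$$|\operatorname{Cov}_P(\varphi_P,f)|^2\lesssim\sum_j2^{-j}\mathbb E_P|\Delta_jf|^2.$$
For each $j$, (2.1) and the first assertion give $\sum_P\mu_P\mathbb E_P|\Delta_jf|^2\le\|f\|^2$. ∎

Define the barycentre, the local coordinate and the parent–child step by
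$$a_P=\langle x\rangle_P,\qquad u=u_P(x)=\frac{x-a_P}{\ell_P},\qquad d=d_{PQ}=\frac{a_Q-a_P}{\ell_P}.$$
Then $\mathbb E_Pd=0$ and $|d|\le2\sqrt n$. Let $d_0,d_1,\dots$ be the successive steps, each normalized by the size of its own parent. For a linear map $L$ from $\mathbb R^n$ to a Euclidean space put
$$\|L\|_P^2=\sum_{j\ge0}2^{-j}\,\mathbb E_P|Ld_j|^2.$$
By (2.2), $\langle|Lu|^2\rangle_P=\sum_j4^{-j}\mathbb E_P|Ld_j|^2$. Hence
$$\|L\|_P^2=\mathbb E_P|Ld|^2+\tfrac12\mathbb E_P\|L\|_Q^2,\qquad\langle|Lu|^2\rangle_P\le\|L\|_P^2\le8n\|L\|_{\rm op}^2.\tag{2.3}$$

We normalize the exterior product by $|y\wedge v|^2=|y|^2|v|^2-(y\cdot v)^2$, and write
$$[v]_P=\|y\mapsto y\wedge v\|_P.$$
We shall use the elementary inequality
$$|(g\cdot y)v-(g\cdot v)y|\le|g|\,|y\wedge v|.\tag{2.4}$$

## 3. The correction terms

Fix $h\in L^2(\mu;\mathbb R^n)$ and $\varepsilon=1/(50n)$. Let $D=D_{PQ}$ be the map $v\mapsto d\wedge v$, and let $M_P=\mathbb E_PD^*D$. Thus $0\le M_P\le4n$.

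Define affine functions of $x$ by
$$J_P(x)=\mu_P^{-1}\int(x-y)\wedge h(y)\,\psi_P(y)\,d\mu(y).$$
Starting from $c_P=0$ on $V_0$, define affine maps $c_P:\mathbb R^n\to\mathbb R^n$ recursively:
$$c_P^+=(1-\varepsilon M_P)c_P+\varepsilon\,\mathbb E_PD^*\frac{J_P-J_Q}{\ell_P},\qquad c_Q=\sum_Pp_{PQ}\,c_P^+.\tag{3.1}$$
Write $c_P(x)=c_P(a_P)+\Gamma_Pu$ and $c_P^+(x)=c_P^+(a_P)+\Gamma_P^+u$. The corrected average is
$$v_P=\langle h\rangle_P-c_P(a_P).$$
These objects are linear in $h$.

Put $\kappa_P=\langle u_P\wedge h\rangle_P$ and $\rho=d\wedge\Delta h-\kappa_P+\frac12\kappa_Q$. By Lemma 2.1, $(\mathbb E_P|\rho|^2)^{1/2}$ is Bessel. Since $J_P=\ell_P(u\wedge\langle h\rangle_P-\kappa_P)$,
$$(J_P-J_Q)/\ell_P=D\langle h\rangle_P+\rho-u\wedge\Delta h.$$
The slopes therefore satisfy
$$\Gamma_P^+y=(1-\varepsilon M_P)\Gamma_Py-\varepsilon\,\mathbb E_PD^*(y\wedge\Delta h),\qquad\Gamma_Q=\tfrac12\sum_Pp_{PQ}\Gamma_P^+.\tag{3.2}$$
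With $v_{PQ}=\langle h\rangle_Q-c_P^+(a_Q)$, the values satisfy
$$v_Q=\sum_Pp_{PQ}v_{PQ},\qquad v_{PQ}=v_P-\varepsilon F_P+\eta,\tag{3.3}$$
where
$$F_P=\mathbb E_PD^*(Dv_P+\rho),\qquad\eta=\Delta h-\Gamma_P^+d,\qquad\mathbb E_P\eta=0.$$

Write $P'\sim P$ if the two vertices have the same level and $|x_P-x_{P'}|_\infty\le2\ell_P$. Define
$$\sigma_P^2=\sum_{P'\sim P}\min(1,\mu_{P'}/\mu_P)\,|v_P-v_{P'}|^2,$$
$$\Omega_P^2=[v_P]_P^2+\sigma_P^2+|\Gamma_P|^2+\mathbb E_P\big(|\Delta h|^2+|\rho|^2\big).$$
The formulas above show that
$$|\Gamma_P^+|^2+|F_P|^2+\mathbb E_P|\eta|^2+|v_P\cdot F_P|\lesssim\Omega_P^2.\tag{3.4}$$

**Lemma 3.1.** *The family $\Omega_P$ is Bessel. So is $|v_P|\mathbf 1_{P\in V_k}$, uniformly in $k$.*

*Proof.* Each quadratic form involves boundedly many linear functionals of $h$, so the rank bounds hold. Normalize $\|h\|=1$.

*Slopes.* By (3.2), Jensen's inequality and (2.1),
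$$\Big(\sum_{V_{k+1}}\mu_Q|\Gamma_Q|^2\Big)^{1/2}\le\frac12\Big(\sum_{V_k}\mu_P|\Gamma_P|^2\Big)^{1/2}+C\Big(\sum_{V_k}\mu_P\mathbb E_P|\Delta h|^2\Big)^{1/2}.$$
Lemma 2.1 gives $\sum_P\mu_P|\Gamma_P|^2\lesssim1$, and hence $\sum_P\mu_P\mathbb E_P|\eta|^2\lesssim1$.

*Energy.* Put $r_P^2=\mathbb E_P|Dv_P|^2$. Then
$$2v_P\cdot F_P\ge r_P^2-\mathbb E_P|\rho|^2,\qquad|F_P|^2\le8n\big(r_P^2+\mathbb E_P|\rho|^2\big).$$
As $8n\varepsilon\le1/2$ and $\mathbb E_P\eta=0$,
$$\mathbb E_P|v_{PQ}|^2\le|v_P|^2-\tfrac\varepsilon2r_P^2+2\varepsilon\,\mathbb E_P|\rho|^2+\mathbb E_P|\eta|^2.$$
On the other hand, (2.1) and the first identity in (3.3) give
$$\sum_{V_k}\mu_P\mathbb E_P|v_{PQ}|^2=\sum_{V_{k+1}}\mu_Q|v_Q|^2+\sum_{V_k}\mu_P\mathbb E_P|v_{PQ}-v_Q|^2.$$
Telescoping yields
$$\sup_k\sum_{V_k}\mu_P|v_P|^2+\sum_P\mu_P\big(r_P^2+\mathbb E_P|v_{PQ}-v_Q|^2\big)\lesssim1.\tag{3.5}$$
This proves the second assertion. With (3.3) it also gives
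$$\sum_P\mu_P\mathbb E_P|v_Q-v_P|^2=\sum_{P,Q}p_{PQ}\,\mu_Q|v_Q-v_P|^2\lesssim1.\tag{3.6}$$

*The term $[v_P]_P$.* By (2.3),
$$[v_P]_P^2=r_P^2+\tfrac12\mathbb E_P[v_P]_Q^2\le r_P^2+\tfrac34\mathbb E_P[v_Q]_Q^2+C\,\mathbb E_P|v_Q-v_P|^2.$$
So the numbers $y_k=\sum_{V_k}\mu_P[v_P]_P^2$ satisfy $y_k\le\frac34y_{k+1}+b_k$, with $b_k\ge0$ and $\sum b_k\lesssim1$. They are bounded by (3.5). Iteration gives $\sum y_k\lesssim1$.

*The term $\sigma_P$.* Levels $k<3$ are covered by (3.5). Suppose $P\sim P'$ have level $k\ge3$. A vertex $R$ of level $k-3$ nearest to $x_P$ is within $\ell^\infty$-distance $6\ell_P<\ell_R$ of both vertices, so it is a common ancestor. We have
$$\min(\mu_P,\mu_{P'})|v_P-v_{P'}|^2\le2\mu_P|v_P-v_R|^2+2\mu_{P'}|v_{P'}-v_R|^2.$$
A parent has at least $2^{-n}$ times the mass of its child. The right side is therefore at most a constant times the sum of the terms of (3.6) along two paths of length three from $R$. Each edge is used boundedly often. ∎

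## 4. Factorization and weights

Fix $A$ as in Theorem D. The expression $\sum_i\lambda_i^*s_i(\cdot)$ is a norm invariant under transposition and complex conjugation. Multiplying $A$ by a phase, taking the real part of its kernel and symmetrizing, we may assume that $A(x,y)$ is real and symmetric.

The kernel $B(x,y)=(x-y)A(x,y)$ defines the row operator $([T_1,A],\dots,[T_n,A])$. Take its singular value decomposition
$$B(x,y)=\sum_{i=1}^ms_i\,g_i(x)h_i(y),$$
with $g_i$ orthonormal in $L^2(\mu;\mathbb R)$ and $h_i$ orthonormal in $L^2(\mu;\mathbb R^n)$. By the triangle inequality, it suffices to bound the integral in Theorem D by a constant times
$$\mathcal N=\sum_i\lambda_i^*s_i.$$

Let $G(x)\in\mathbb R^m$ have entries $\sqrt{s_i}\,g_i(x)$. Let $H(y)$ be the $n\times m$ matrix with columns $\sqrt{s_i}\,h_i(y)$. Then $B(x,y)=H(y)G(x)$. Abbreviate $G_P=\langle G\rangle_P$ and $H_P=\langle H\rangle_P$.

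From now on we apply §3 to each column of $H$. Thus $v_P$ and $c_P(x)$ are $n\times m$ matrices. Norms are Hilbert–Schmidt norms, and quadratic quantities such as $\Omega_P^2$ are summed over the columns.

Antisymmetry of $B$ gives, for any two vertices,
$$H_QG_P=-H_PG_Q,\qquad\text{in particular}\quad H_PG_P=0.\tag{4.1}$$
Since $(x-y)\wedge B(x,y)=0$, we have $J_P(x)G(x)=0$ for $\mu$-almost every $x$. Induction in (3.1) now gives the essential property of the corrections:
$$c_P(x)G(x)=0\quad\text{for }\mu\text{-a.e. }x.\tag{4.2}$$

Fix a terminal level $N$. No constant will depend on $N$ or $m$. Put $P^*=x_P+[-3\ell_P,3\ell_P)^n$ and
$$\Lambda_P=\max\ 2^{-j/4}\,\mu(Q^*)/\ell_Q.$$
The maximum is over $j\ge0$ and the $j$-th generation descendants $Q$ of $P$ of level at most $N$. Set $\Lambda_P=0$ at levels greater than $N$. Then
$$\mu_P\le\mu(P^*)\le\ell_P\Lambda_P\ \text{ at levels }\le N,\qquad\Lambda_Q\le2^{1/4}\Lambda_P\ \text{ for children }Q.\tag{4.3}$$
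For a family of numbers $t_P$, write $\mathcal S(t)=\sum_P\Lambda_P\mu_Pt_P$. This is a finite sum.

**Lemma 4.1.** *For a Bessel family $t_P$ on the appropriate space, $\mathcal S(t(G)^2)\lesssim\mathcal N$ and $\mathcal S(t(H)^2)\lesssim\mathcal N$. In particular, $\mathcal S(\Omega^2)\lesssim\mathcal N$.*

*Proof.* Put $t_{Pi}=\mu_Pt_P(g_i)^2$. Then $\sum_Pt_{Pi}\lesssim1$. Also $\sum_it_{Pi}\lesssim1$, because the form $\mu_Pt_P^2$ has bounded norm and bounded rank.

For each $P$ of level at most $N$, choose $j(P)\ge0$ and a dyadic cube $I(P)\subset P^*$ of side $2^{-j(P)}\ell_P$ such that
$$\Lambda_P\le6^n2^{-j(P)/4}\lambda_{I(P)},\qquad\text{where }\lambda_I=\mu(I)/\ell(I).$$
Each pair $(I,j)$ is chosen boundedly often. Hence the matrix
$$t'_{Ii}=\sum_{P:\,I(P)=I}2^{-j(P)/4}t_{Pi}$$
has bounded row and column sums. It follows that $\sum_{i\le r}\sum_I\lambda_It'_{Ii}\lesssim\sum_{i\le r}\lambda_i^*$ for every $r$. Summation by parts gives
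$$\mathcal S(t(G)^2)\lesssim\sum_{I,i}\lambda_It'_{Ii}s_i\lesssim\mathcal N.$$
The proof for $H$ is the same. ∎

## 5. Oscillation of the density

Let $q=n+3$. Let $\mathcal F$ be the set of functions supported in $[-2,2]^n$ with $C^q$ norm at most $1$. For $P$ of level less than $N$ put
$$b_P(f)=\int(\nabla f)\Big(\frac{y-x_P}{\ell_P}\Big)d\mu(y),\qquad\delta_P=\frac{\sup_{f\in\mathcal F}|b_P(f)^{T}v_P|}{\ell_P\Lambda_P}.$$
Set $\delta_P=0$ at the other levels.

**Proposition 5.1.** $\mathcal S(\delta^2)\lesssim\mathcal N$.

*Proof.* **Step 1: a kernel.** We identify radial functions with their profiles. Take a nonzero radial $\chi\ge0$ in $C_c^\infty(\{|z|<1/8\})$. Let $f_0=\chi*\chi$ and define
$$\Psi_0(z)=\int_0^1s^{q+2}f_0(z/s)\,ds,\qquad\Psi(z)=\int_{1/2}^1\Psi_0(z/r)\,dr,\qquad\Theta(t)=-\frac{\Psi_0'(t)}t.$$
These functions are supported in $|z|\le1/4$, and $\Psi\in C^{q+2}$. The radial function $g_0=-f_0'(t)/t$ is smooth, and $\Theta=\int_0^1s^qg_0(\cdot/s)\,ds$. Thus $\Theta\in C^q$.

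Since $\hat f_0\ge0$ and $\hat f_0(0)>0$,
$$\hat\Psi(\omega)\gtrsim(1+|\omega|)^{-(q+n+3)}=(1+|\omega|)^{-2q}.\tag{5.1}$$
Moreover, $-\Psi''(t)=-\int_1^2\Psi_0''(st)\,ds=2\Theta(2t)-\Theta(t)$. The formula for the Hessian of a radial function gives
$$-\nabla^2\Psi(z)=\big(2\Theta(2z)-\Theta(z)\big)I+b(z)\big(|z|^2I-zz^T\big).\tag{5.2}$$
Here $b=(\Psi''-\Psi'/t)/t^2$ is bounded, because the profile is even and $C^4$.

**Step 2: a positive energy.** Fix $k<N$ and write $\ell=2^{-k}$. Let
$$w_k=\sum_{P\in V_k}\psi_Pv_P,\qquad P^\sharp=x_P+[-2\ell,2\ell]^n.$$
Only vertices $P'\sim P$ contribute to $w_k$ on $P^\sharp$. For these, $\mu_{P'}\le\ell\Lambda_P\min(1,\mu_{P'}/\mu_P)$ and $\int\psi_P\psi_{P'}\,d\mu\le\min(\mu_P,\mu_{P'})$. Jensen's inequality gives
$$\int_{P^\sharp}|w_k-v_P|^2d\mu\le\ell\Lambda_P\sigma_P^2,\qquad\langle|w_k-v_P|^2\rangle_P\le\sigma_P^2.\tag{5.3}$$

Put
$$\mathcal E_k=-\ell^{-1}\iint w_k(x)\cdot(\nabla^2\Psi)\Big(\frac{x-y}\ell\Big)w_k(y)\,d\mu(x)\,d\mu(y).$$
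After rescaling to unit mesh, (5.1) says that $\ell\mathcal E_k$ dominates the squared Sobolev $H^{-q}$ norm of $\operatorname{div}(w_k\mu)$. The sets $P^\sharp$ have bounded overlap. Duality with $H^q$ therefore gives, for any $f_P\in\mathcal F$,
$$\sum_{P\in V_k}\Big|\int(\nabla f_P)\Big(\frac{y-x_P}\ell\Big)^Tw_k(y)\,d\mu(y)\Big|^2\lesssim\ell\mathcal E_k.$$
By (5.3), replacing $w_k$ with $v_P$ changes each integral by $O(\ell\Lambda_P\sigma_P)$. Using $\mu_P\le\ell\Lambda_P$, we obtain
$$\sum_{V_k}\Lambda_P\mu_P\delta_P^2\le C\mathcal E_k+C\sum_{V_k}\Lambda_P\mu_P\Omega_P^2.\tag{5.4}$$

Let $\Theta_k$ be the operator on $L^2(\mu)$ with kernel $2^k\Theta(2^k(x-y))$. The first term of (5.2) contributes $((\Theta_{k+1}-\Theta_k)w_k,w_k)$ to $\mathcal E_k$. The second contributes at most
$$C\ell^{-3}\iint_{|x-y|\le\ell/4}|(x-y)\wedge w_k(x)|^2\,d\mu\,d\mu.$$
On this region $\sum_P\psi_P(x)\psi_P(y)\ge16^{-n}$. By (2.3) and (5.3), the last expression is therefore $\lesssim\sum_{V_k}\ell^{-1}\mu_P^2([v_P]_P^2+\sigma_P^2)$. Hence
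$$\mathcal E_k\le((\Theta_{k+1}-\Theta_k)w_k,w_k)+C\sum_{V_k}\Lambda_P\mu_P\Omega_P^2.\tag{5.5}$$

**Step 3: changing the level.** By (3.3), $\mu$-almost everywhere,
$$\zeta:=w_{k+1}-w_k=\sum_{P\in V_k}\sum_Qp_{PQ}\psi_Q\,(\eta-\varepsilon F_P).$$
The coefficients $p_{PQ}\psi_Q$ sum to $1$. We use the identity
$$(\Theta_{k+1}w_k,w_k)=(\Theta_{k+1}w_{k+1},w_{k+1})-2(\Theta_{k+1}w_k,\zeta)-(\Theta_{k+1}\zeta,\zeta).\tag{5.6}$$
For $x\in\operatorname{supp}\psi_P$, the kernel of $\Theta_{k+1}$ has $L^1(\mu)$ norm $\lesssim\Lambda_P$ in $y$. By symmetry of the kernel, Jensen's inequality and (3.4),
$$|(\Theta_{k+1}\zeta,\zeta)|\lesssim\sum_{V_k}\Lambda_P\mu_P\Omega_P^2.$$

For the middle term put $\vartheta=\Theta_{k+1}1$, a function defined on all of $\mathbb R^n$. On the convex set $\operatorname{supp}\psi_P$,
$$|\vartheta|+\ell|\nabla\vartheta|\lesssim\Lambda_P,\qquad\ell\,|\nabla\vartheta^Tv_P|\lesssim\Lambda_P\delta_P.$$
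The second bound holds because the relevant translates of $\Theta(2\,\cdot)$ are bounded multiples of members of $\mathcal F$.

Integrate along the segment from $a_P$ to $x$ and use (2.4). This gives
$$|(\vartheta(x)-\vartheta(a_P))v_P|\lesssim\Lambda_P\big(\delta_P+|u\wedge v_P|\big).$$
Also $|\Theta_{k+1}w_k(x)-\vartheta(x)v_P|\lesssim\Lambda_P\sigma_P$ by (5.3). Consequently
$$\big\langle|\Theta_{k+1}w_k-\vartheta(a_P)v_P|^2\big\rangle_P^{1/2}\lesssim\Lambda_P(\delta_P+\Omega_P).$$

Now
$$(\Theta_{k+1}w_k,\zeta)=\sum_{V_k}\mu_P\,\mathbb E_P\big[\langle\Theta_{k+1}w_k\rangle_Q\cdot(\eta-\varepsilon F_P)\big].$$
Since $\mathbb E_P\eta=0$, the constant $\vartheta(a_P)v_P$ contributes only $-\varepsilon\vartheta(a_P)\,v_P\cdot F_P$ to the expectation. By (3.4) and Cauchy–Schwarz,
$$|(\Theta_{k+1}w_k,\zeta)|\lesssim\sum_{V_k}\Lambda_P\mu_P\big(\Omega_P^2+\delta_P\Omega_P\big).$$

**Step 4: summation.** Sum (5.4)–(5.6) over $k<N$. The terms $(\Theta_kw_k,w_k)$ telescope. For $k=0$ and $k=N$, Lemmas 3.1 and 4.1 give
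$$|(\Theta_kw_k,w_k)|\lesssim\sum_{V_k}\Lambda_P\mu_P|v_P|^2\lesssim\mathcal N.$$
Thus $\mathcal S(\delta^2)\lesssim\mathcal N+\mathcal S(\delta^2)^{1/2}\mathcal N^{1/2}$. The sum $\mathcal S(\delta^2)$ is finite, so the proposition follows. ∎

## 6. The paraproduct estimate

Identity (4.2) involves $c_P(x)$, whereas $v_P$ involves $c_P(a_P)$. The resulting error is measured by
$$e_P=\|y\mapsto(\Gamma_Py)G_P\|_P.$$

**Lemma 6.1.** $\mathcal S(e)\lesssim\mathcal N$.

*Proof.* Put
$$\omega_P^2=\mathbb E_P|\Delta G|^2+\sum_j\Big(|\operatorname{Cov}_P(u_j,G)|^2+\mathbb E_P|\operatorname{Cov}_Q(u_j,G)|^2\Big).$$
Lemmas 2.1 and 4.1 give $\mathcal S(\omega^2)\lesssim\mathcal N$.

Let $\mathbf e_j$ be the standard basis of $\mathbb R^n$. Expanding the identity $\langle c_PG\rangle_Q-\langle c_PG\rangle_P=0$, which follows from (4.2), gives
$$-c_P(a_P)\Delta G=(\Gamma_Pd)G_Q+\sum_j(\Gamma_P\mathbf e_j)\big(\operatorname{Cov}_Q(u_j,G)-\operatorname{Cov}_P(u_j,G)\big).$$
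Writing $G_Q=G_P+\Delta G$ and using (2.3), we get
$$\mathbb E_P|c_P(a_P)\Delta G|\le e_P+C\Omega_P\omega_P.$$
By (4.1), $(\Delta H)G_P=-H_P\Delta G=-v_P\Delta G-c_P(a_P)\Delta G$. Therefore
$$\mathbb E_P\big[(\Delta H)G_P\big]_P\le\sqrt{8n}\,e_P+C\Omega_P\omega_P.$$

In (3.2) we have $\|1-\varepsilon M_P\|\le1$ and $\|D^*\|\le2\sqrt n$. Since $2\sqrt n\sqrt{8n}<6n$,
$$e_P^+:=\|y\mapsto(\Gamma_P^+y)G_P\|_P\le(1+6n\varepsilon)e_P+C\Omega_P\omega_P.$$
The second identity in (3.2) gives
$$e_Q\le\tfrac12\sum_Pp_{PQ}\Big(\|y\mapsto(\Gamma_P^+y)G_P\|_Q+C\Omega_P|\Delta G|\Big).$$

Multiply by $\Lambda_Q\mu_Q$ and sum. We use (2.1), (4.3), the bound $\mathbb E_P\|L\|_Q\le\sqrt2\|L\|_P$ from (2.3), and $e_P=0$ on $V_0$. The result is
$$\mathcal S(e)\le2^{-1/4}\mathcal S(e^+)+C\mathcal S(\Omega\omega)\le2^{-1/4}(1+6n\varepsilon)\,\mathcal S(e)+C\mathcal N.$$
The coefficient is $2^{-1/4}\cdot1.12<0.95$, and $\mathcal S(e)$ is finite. ∎

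Call vectors $b_P\in\mathbb R^n$, indexed by the vertices of level less than $N$, *admissible* if
$$|b_P|\lesssim1,\qquad\mu_P|b_P^Tv_P|\lesssim\ell_P\Lambda_P(\delta_P+\Omega_P).$$

**Proposition 6.2.** *If $b_P$ is admissible and $\varphi_P$ is regular, then*
$$\sum_{k<N}\sum_{P\in V_k}\frac{\mu_P^2}{\ell_P}\,\big|b_P^TH_P\operatorname{Cov}_P(\varphi_P,G)\big|\lesssim\mathcal N.$$

*Proof.* Put $\varphi^\circ=\varphi_P-\langle\varphi_P\rangle_P$. By (4.2), $\langle\varphi^\circ c_PG\rangle_P=0$. Expanding gives
$$H_P\operatorname{Cov}_P(\varphi_P,G)=v_P\operatorname{Cov}_P(\varphi_P,G)-\langle\varphi^\circ\,(\Gamma_Pu)G_P\rangle_P-\sum_j(\Gamma_P\mathbf e_j)\operatorname{Cov}_P(\varphi^\circ u_j,G).$$
The middle term is $O(e_P)$ by (2.3). Hence each summand in the proposition is at most a constant times
$$\Lambda_P\mu_P\Big((\delta_P+\Omega_P)|\operatorname{Cov}_P(\varphi_P,G)|+e_P+\Omega_P\sum_j|\operatorname{Cov}_P(\varphi^\circ u_j,G)|\Big).$$
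Apply Cauchy–Schwarz, Lemmas 2.1, 4.1 and 6.1, and Proposition 5.1. ∎

## 7. Proof of Theorem D

Choose a real radial $\phi\in C_c^\infty(\{|z|<1/4\})$ with $\int\phi^2=1$. Put
$$f=\phi*\phi,\qquad K(z)=f(z)+z\cdot\nabla f(z).$$
Then $K(0)=1$. For $Y\in\mathbb R^n$ and $r>0$, write $x'=(x-Y)/r$, $y'=(y-Y)/r$ and $z=x'-y'$. Define
$$k_{Y,r}(x,y)=\phi(x')\,z\cdot\nabla\phi(y')-\phi(y')\,z\cdot\nabla\phi(x')+(z\cdot\nabla\phi(x'))(z\cdot\nabla\phi(y')).$$
With $t=|z|$, integration by parts gives
$$\int k_{Y,r}(x,y)\frac{dY}{r^n}=-2tf'(t)-t^2f''(t)=r\frac{\partial}{\partial r}K\Big(\frac{x-y}r\Big).$$
Set $Z(Y,r)=\iint k_{Y,r}A\,d\mu\,d\mu$. Then
$$\iint A(x,y)\big(K(x-y)-K(2^N(x-y))\big)\,d\mu\,d\mu=\int_{2^{-N}}^1\int Z(Y,r)\,\frac{dY\,dr}{r^{n+1}}.\tag{7.1}$$

Parametrize the domain by $Y=x_P+\ell_P\theta$ and $r=s\ell_P$, where $P$ has level less than $N$, $\theta\in[-\frac12,\frac12)^n$ and $s\in(\frac12,1]$. The measure becomes $s^{-n-1}d\theta\,ds$. We show, uniformly in $\theta$ and $s$, that
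$$\sum_P|Z(x_P+\ell_P\theta,s\ell_P)|\lesssim\mathcal N.\tag{7.2}$$

On the support of $\phi(x')$ we have $\psi_P\ge4^{-n}$. Thus discarded vertices contribute nothing, and the functions
$$\alpha(x)=\frac{\phi(x')}{\psi_P(x)},\qquad\xi(x)=\frac{\nabla\phi(x')}{\psi_P(x)},\qquad U(x)=\frac{x-a_P}r$$
form regular families. The first two are extended by zero. Put
$$\bar\alpha=\langle\alpha\rangle_P,\qquad\bar\xi=\langle\xi\rangle_P,\qquad\xi^\circ=\xi-\bar\xi,\qquad W=\langle\xi U^T\rangle_P.$$
Note that $z=U(x)-U(y)$ and $\langle U\rangle_P=0$. Define the vector kernel
$$R(x,y)=\alpha(x)\xi(y)-\alpha(y)\xi(x)+(z\cdot\xi^\circ(x))\,\xi^\circ(y)+\big(z\cdot(\xi^\circ(x)+\xi^\circ(y)+\bar\xi)\big)\bar\xi.$$
Then $k_{Y,r}=\psi_P(x)\psi_P(y)\,z\cdot R$. Since $zA=B/r$,
$$Z(Y,r)=\frac{\mu_P^2}r\,\big\langle R(x,y)^TH(y)G(x)\big\rangle_{P\times P},$$
where both variables are averaged with $\langle\cdot\rangle_P$.

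The kernel $R$ is a sum of boundedly many terms $\varphi(x)\tilde\varphi(y)\mathbf e_j$ with regular factors. Split each factor into its mean and its centred part. This produces three kinds of terms.

*Both factors constant.* These terms contribute zero, because $H_PG_P=0$.

*Both factors centred.* Such a term contributes at most
$$C\Lambda_P\mu_P\,|\operatorname{Cov}_P(\tilde\varphi,H)|\,|\operatorname{Cov}_P(\varphi,G)|.$$
The sum over $P$ is $\lesssim\mathcal N$ by Lemmas 2.1 and 4.1.

*Exactly one factor centred.* These terms add up to the centred marginals of $R$. Up to additive constants, the averages of $R$ in $y$ and in $x$ are respectively
$$\varphi_1(x)\bar\xi-(\bar\alpha I+W)\xi^\circ(x)\qquad\text{and}\qquad\varphi_2(y)\bar\xi+(\bar\alpha+\operatorname{tr}W)\xi^\circ(y),$$
with regular scalar functions $\varphi_1,\varphi_2$. Antisymmetry of $B$ gives $\operatorname{Cov}_P(\varphi,H)G_P=-H_P\operatorname{Cov}_P(\varphi,G)$. So Proposition 6.2 handles both marginals, provided that the vectors
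$$\bar\xi,\qquad(\bar\alpha I+W)\mathbf e_j,\qquad(\bar\alpha+\operatorname{tr}W)\mathbf e_j$$
are admissible.

All these vectors are bounded. For the first two kinds,
$$\mu_P\bar\xi=r\int\nabla_y\big(\phi(y')\big)\,d\mu(y),\qquad\mu_P(\bar\alpha I+W)\mathbf e_j=r\int\nabla_y\big(U_j(y)\phi(y')\big)\,d\mu(y).$$
These are bounded multiples of vectors $b_P(g)$ with $g\in\mathcal F$, so admissibility follows from the definition of $\delta_P$. For the third kind, (2.4) and (2.3) give
$$\big|(\bar\alpha+\operatorname{tr}W)v_P-(\bar\alpha I+W)^Tv_P\big|=\big|\langle(\xi\cdot U)v_P-U\xi^Tv_P\rangle_P\big|\lesssim[v_P]_P.$$
Its admissibility therefore follows from that of the second kind and (4.3).

This proves (7.2), so (7.1) is $O(\mathcal N)$ uniformly in $N$. Since $\lambda^0(\mu)$ is bounded, $\mu$ has no atoms, and the diagonal is $\mu\times\mu$-null. By dominated convergence, the term containing $K(2^N(x-y))$ tends to zero. Theorem D follows. ∎

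## 8. Proofs of the main results

### Theorem A: the lower bound

Let $\nu\ll\mu$ satisfy $\Phi^*(\lambda^k(\nu))\le1$. By monotonicity we may assume that $\nu$ lives on finitely many sheets, with restrictions $\nu_a$. Multiplication by $(d\nu/d\mu)^{1/2}$ identifies $\bigoplus_aL^2(\nu_a)$ with a reducing subspace for $\tau$.

Let $A_m\to1$ weakly be finite rank positive contractions, and let $A_m^a$ be the compression of $A_m$ to $L^2(\nu_a)$. Write
$$K(2^kz)=\int g(\omega)e^{-i\omega\cdot z}\,d\omega,$$
where $g$ is a Schwartz function with integral $1$. Dominated convergence gives
$$\iint A_m^a(x,y)K(2^k(x-y))\,d\nu_a\,d\nu_a=\int g(\omega)\big(A_m^ae^{i\omega\cdot x},e^{i\omega\cdot x}\big)\,d\omega\longrightarrow\nu_a(\mathbb R^n).$$

Apply Theorem D on each sheet and add. The definition of $\Phi^*$ gives
$$\nu(X)\le C_n\liminf_m\sum_j\Big|\bigoplus_a[T_j,A_m^a]\Big|_\Phi\le nC_n\liminf_m\max_j|[T_j,A_m]|_\Phi.$$
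The last step uses that block diagonal compression is contractive for $|\cdot|_\Phi$. Thus $\gamma_\Phi(\tau)\le nC_nk_\Phi(\tau)$.

### Theorem A: the upper bound

Let $\gamma_\Phi(\tau)<t<\infty$ and fix $k$. For a finitely supported family $\beta\ge0$ on $\mathcal D_k$ put
$$g_\beta=\sum_I\frac{\beta_I}{\ell(I)}\mathbf 1_I.$$
We claim that $1$ lies in the $L^1(\mu)$-closure of the convex set
$$\mathcal C=\{g\in L^1(\mu):\ g\le g_\beta\text{ for some }\beta\text{ with }\Phi(\beta)\le t\}.$$
Otherwise, Hahn–Banach gives $w\in L^\infty(\mu)$ with $\int w\,d\mu>\sup_{g\in\mathcal C}\int wg\,d\mu$. Since $\mathcal C$ is downward closed, $w\ge0$. The measure $\nu=w\mu$ then satisfies $\nu(X)>t\,\Phi^*(\lambda^k(\nu))$, which contradicts $t>\gamma_\Phi(\tau)$.

We can therefore choose $\beta$ with
$$\Phi(\beta)\le t,\qquad\mu(X\setminus X_k)<2^{-k},\qquad\text{where }X_k=\{g_\beta\ge\tfrac12\}.\tag{8.1}$$

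For $p\in\mathbb Z$ let $\mathcal I_p=\{I:2^{-p-1}<\beta_I\le2^{-p}\}$. For $I\in\mathcal I_p$ put
$$\rho_I=\frac{2^{-p}}{\ell(I)},\qquad E_I=I\setminus\bigcup\{I'\in\mathcal I_p:\ I'\subsetneq I\}.$$
For fixed $p$ the sets $E_I$ are disjoint. Let $g=\sum_I\rho_I\mathbf 1_{E_I}$. Summing a geometric series over the cubes of $\mathcal I_p$ that contain a given point shows that $g\ge g_\beta/2$. Hence $f=g^{-1/2}\mathbf 1_{X_k}$ satisfies $0\le f\le2$.

Let $\Pi_I$ be the orthogonal projection onto $\mathbb Cf\mathbf 1_{E_I}$, and set
$$A_k=\sum_I\rho_I\,f\,\Pi_I\,f.$$
This operator has finite rank, and $0\le A_k\le f^2g=\mathbf 1_{X_k}$.

For $h\in C_c(X)$, let $o_k(h)$ be its largest oscillation on a cube of $\mathcal D_k$. Then
$$((\mathbf 1_{X_k}-A_k)h,h)=\sum_I\rho_I\operatorname{dist}\big(fh\mathbf 1_{E_I},\,\mathbb Cf\mathbf 1_{E_I}\big)^2\le o_k(h)^2\mu(X).$$
Together with (8.1), this shows that $A_k\to1$ weakly.

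The commutator $[T_j,\Pi_I]$ acts in $L^2(E_I)$, has rank at most $2$, and has norm at most $\ell(I)$. So $C_p=\sum_{I\in\mathcal I_p}\rho_I[T_j,\Pi_I]$ has norm at most $2^{-p}$ and rank at most $2\#\mathcal I_p$.

Put $C=\sum_pC_p$, and let $(\beta_i^*)$ be the decreasing rearrangement of $\beta$. If $2^{-p-1}<\beta_i^*\le2^{-p}$, the classes $\mathcal I_{p'}$ with $p'<p$ contain at most $i-1$ cubes in total. Hence
$$s_{2i}(C)\le s_{2i-1}(C)\le\sum_{p'\ge p}2^{-p'}\le4\beta_i^*.$$
If $\beta_i^*=0$, both singular values vanish. Therefore
$$|[T_j,A_k]|_\Phi=|fCf|_\Phi\le4\cdot8\,\Phi(\beta)\le32t.$$
This proves the upper bound.

It remains to deduce the last assertion of Theorem A. If $\gamma_\Phi(\tau)>0$, a nonzero measure $\nu$ in its definition can be taken on one sheet. It equals $\mu_\xi$ for $\xi=(d\nu/d\mu)^{1/2}$. The family $\lambda^0(\nu)$ has only finitely many more nonzero entries than $\lambda^k(\nu)$, so $\Phi^*(\lambda^0(\mu_\xi))<\infty$. Conversely, suppose this norm is finite for some $\xi\ne0$. A multiple of the restriction of $|\xi|^2\mu$ to a suitable sheet then shows that $\gamma_\Phi(\tau)>0$. ∎

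### Theorem B

Now $\Phi$ is the $\ell^1$ norm and $\Phi^*$ is the supremum norm. Extend $\mathcal H^1$ to $X$ by summing over the sheets, and put
$$\mathcal L=\inf\{\mathcal H^1(E):\ E\subset X\text{ Borel},\ \mu(X\setminus E)=0\}.$$
Use the standard model in which the $a$-th sheet carries the spectral measure class restricted to $\{m\ge a\}$. Then $\mathcal L=\inf_m\int m\,d\mathcal H^1$. By Theorem A it suffices to prove $\gamma_\Phi(\tau)\asymp\mathcal L$.

Suppose $\nu\ll\mu$ and $\nu(I)\le\ell(I)$ on $\mathcal D_k$. A set of small diameter $r>0$ meets at most $2^n$ dyadic cubes whose side lies in $(r,2r]$. So $\nu(E)\le2^{n+1}\mathcal H^1(E)$ for every Borel set $E$. Hence $\gamma_\Phi(\tau)\le2^{n+1}\mathcal L$.

Conversely, let $\gamma_\Phi(\tau)<t<\infty$ and take $\beta$ and $X_k$ from (8.1). For $0<r<1/2$, let $\mathcal U_r$ consist of the cubes $I$ with
$$\sum_{I'\supsetneq I}\frac{\beta_{I'}}{\ell(I')}<r\le\sum_{I'\supseteq I}\frac{\beta_{I'}}{\ell(I')}.$$
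These cubes cover $X_k$, and
$$\int_0^{1/2}\sum_{I\in\mathcal U_r}\ell(I)\,dr\le\sum_I\beta_I\le t.$$
Thus $X_k$ has a cover by cubes of $\mathcal D_k$ with total side length at most $2t$. It follows that
$$\mathcal H^1\Big(\bigcap_{k\ge k_0}X_k\Big)\le2\sqrt n\,t\qquad\text{for every }k_0.$$
These sets increase with $k_0$, and their union has full $\mu$-measure by Borel–Cantelli. Hence $\mathcal L\le2\sqrt n\,t$.

Finally, the infimum defining $\mathcal L$ is attained by intersecting a minimizing sequence. So $\mathcal L=0$ exactly when the spectral measure is carried by an $\mathcal H^1$-null set. ∎

### Corollary C

Xia's theorem [X1] states the following. If two commuting tuples differ by trace class operators, then their restrictions to the orthogonal complements of the largest reducing subspaces on which they are diagonalizable modulo the trace class are unitarily equivalent. By Theorem B these restrictions are $\tau_c$ and $\tau'_c$.

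For the converse, write $\simeq$ for unitary equivalence modulo the trace class. Voiculescu's absorption theorem [V1, §2] gives $\tau\oplus\varsigma\simeq\tau$ whenever $\varsigma$ is a commuting tuple with $k_1(\varsigma)=0$ and with spectrum in the essential spectrum of $\tau$. Under our hypotheses this yields
$$\tau\simeq\tau\oplus\tau'_s=\tau_c\oplus\tau_s\oplus\tau'_s\cong\tau'\oplus\tau_s\simeq\tau'.\qquad∎$$

## References

[BKK] H. Bercovici, L. Kérchy, R. Kovac, *Obstructions to diagonalization modulo Lorentz ideals*, Pacific J. Math. 191 (1999).

[BV] H. Bercovici, D. Voiculescu, *The analogue of Kuroda's theorem for n-tuples*, Oper. Theory Adv. Appl. 41 (1989).

[CT] A. Chang, X. Tolsa, *Analytic capacity and projections*, J. Eur. Math. Soc. 22 (2020).

[DV] G. David, D. Voiculescu, *s-numbers of singular integrals for the invariance of absolutely continuous spectra in fractional dimensions*, J. Funct. Anal. 94 (1990).

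[E] K. I. Eroğlu, *On planar self-similar sets with a dense set of rotations*, Ann. Acad. Sci. Fenn. Math. 32 (2007).

[GI] D. Guido, T. Isola, *Dimensions and spectral triples for fractals in $\mathbb R^N$*, arXiv:math/0404295.

[Gl] R. A. Glickfield, *The quasicentral modulus associated with a class of nonself-similar fractals*, arXiv:2503.01730.

[II] K. Ikeda, M. Izumi, *Quasicentral modulus and self-similar sets: a supplementary result to Voiculescu's work*, arXiv:2302.00409.

[RS] R. Rochberg, S. Semmes, *Nearly weakly orthonormal sequences, singular value estimates, and Calderón–Zygmund operators*, J. Funct. Anal. 86 (1989).

[V1] D. Voiculescu, *Some results on norm-ideal perturbations of Hilbert space operators*, J. Operator Theory 2 (1979).

[V2] D. Voiculescu, *Commutants mod normed ideals*, arXiv:1810.12497.

[V3] D. Voiculescu, *The formula for the quasicentral modulus in the case of spectral measures on fractals*, J. Fractal Geom. 8 (2021).

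[Vo] J. Voigt, *Perturbation theory for commutative m-tuples of self-adjoint operators*, J. Funct. Anal. 25 (1977).

[X1] J. Xia, *An analogue of the Kato–Rosenblum theorem for commuting tuples of self-adjoint operators*, Comm. Math. Phys. 198 (1998).

[X2] J. Xia, *Diagonalization and unitary equivalence modulo Schatten p-classes*, J. Funct. Anal. 175 (2000).

[X3] J. Xia, *Singular integral operators and norm ideals satisfying a quantitative variant of Kuroda's condition*, J. Funct. Anal. 228 (2005).

[X4] J. Xia, *Diagonalization modulo a class of Orlicz ideals*, J. Funct. Anal. 239 (2006).

[X5] J. Xia, *A condition for diagonalization modulo arbitrary norm ideals*, J. Funct. Anal. 255 (2008).
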